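\documentclass[12pt,oneside,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[T1]{fontenc}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\bE}{\boldsymbol{E}}
\newcommand{\om}{\omega}
\newcommand{\var}{\varepsilon}
\newcommand{\imat}{\sqrt{-1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ran}{Ran}
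\DeclareMathOperator{\rank}{rk}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\vol}{vol}
\allowdisplaybreaks

\begin{document}

\title[Rigidity and flexibility of Berezin--Toeplitz operators]
{Semi-classical rigidity and flexibility of Berezin--Toeplitz
operators at the scale $\hbar^{1/3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We find the precision at which the Berezin--Toeplitz quantization of a
compact symplectic manifold determines the symplectic form. If the
action of a diffeomorphism on Toeplitz operators is implemented by
unitary operators with error $o(\hbar^{1/3})$, then the diffeomorphism
is symplectic. On the other hand, every volume-preserving
diffeomorphism isotopic to the identity is implemented with error
$O(\hbar^{1/3})$, in operator norm and uniformly over Lipschitz symbols.
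\end{abstract}
\maketitle
\setcounter{section}{-1}

\tableofcontents

\section{Introduction}\label{s0}

This paper determines how precisely the Toeplitz operators of a compact
symplectic manifold must be known in order to recover the symplectic
form. The threshold is $\hbar^{1/3}$, which is much coarser than the
quantum length $\hbar^{1/2}$.

Quantization turns functions on a phase space into self-adjoint
operators, and canonical transformations into unitary operators. Both
correspondences hold only up to errors which vanish with $\hbar$. One
would therefore like to know which part of the classical geometry
survives an error of a given size. Since Gromov's work \cite{Gr} it is
known that symplectic maps are far more constrained than
volume-preserving ones, and Polterovich \cite{Po12,Po16} has proposed
to look for this rigidity in quantum mechanics.

We work with the Berezin--Toeplitz quantization, which goes back to
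Berezin \cite{Be} and Boutet de Monvel--Guillemin \cite{BG}. Its
semi-classical properties were established by
Bordemann--Meinrenken--Schlichenmaier \cite{BMS} for K\"ahler
manifolds. We use the version of Ma--Marinescu \cite{MM07,MM08}, which
applies to symplectic manifolds.

Let $(X,\om)$ be a compact connected symplectic manifold of dimension
$2n$, with a prequantum line bundle $L$ and an auxiliary Hermitian
bundle $E$. Let $P_p$ be the orthogonal projection on the kernel
$\mH_p$ of the spin$^c$ Dirac operator of $L^p\otimes E$, and let
$T_{f,p}=P_pfP_p$. Here $\hbar=1/p$. For smooth functions $f,g$, as
$p\to\infty$,
\begin{equation}\label{0.1}
\norm{T_{f,p}}\to\norm{f}_\infty,\qquad
\norm{T_{f,p}T_{g,p}-T_{fg,p}}\to0,\qquad
\frac{\Tr T_{f,p}}{\dim\mH_p}\to\fint_Xf\,\om^n,
\end{equation}
where $\fint$ denotes the mean value, and
\begin{equation}\label{0.2}
[T_{f,p},T_{g,p}]=\frac{\imat}{p}\,T_{\{f,g\},p}+O(p^{-2}).
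\end{equation}
Motivated in part by \cite{Po12}, Barron--Ma--Marinescu--Pinsonnault
\cite{BMMP} proved \eqref{0.1} for continuous symbols, and \eqref{0.2}
with remainder $o(p^{-1})$ for $\cC^2$ symbols. Sharper remainders were
obtained by Charles--Polterovich \cite{CP1}.

The relations \eqref{0.1} involve only the topology of $X$ and the
Liouville measure. The symplectic form first appears in \eqref{0.2}, at
order $p^{-1}$, and this information looks fragile. Indeed, by a
theorem of Kachkovskiy--Safarov \cite{KS}, a perturbation of size
$O(p^{-1/2})$ makes any two self-adjoint operators $T_{f,p}$, $T_{g,p}$
as above commute. To measure how much of $\om$ is stable, we attach to a
diffeomorphism $\varphi$ of $X$ the smallest error with which it can be
quantized,
\begin{equation}\label{0.3}
\delta_p(\varphi)=\inf_{U}\ \sup_{\Lip(f)\leqslant1}
\norm{U\,T_{f,p}\,U^*-T_{f\circ\varphi,p}}\,.
\end{equation}
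The infimum is over all unitary operators on $\mH_p$, and the supremum
is over real Lipschitz functions. Our main result, Theorem \ref{t6.2},
states that for every $\varphi$ isotopic to the identity
\begin{equation}\label{0.4}
\begin{aligned}
\delta_p(\varphi)&\asymp1
&&\text{if $\varphi^*\om^n\neq\om^n$},\\
\delta_p(\varphi)&\asymp p^{-1/3}
&&\text{if $\varphi^*\om^n=\om^n$ and $\varphi^*\om\neq\om$},\\
\delta_p(\varphi)&=O(p^{-1/2})
&&\text{if $\varphi^*\om=\om$}.
\end{aligned}
\end{equation}
The first line follows at once from \eqref{0.1}. The third is a version
for Lipschitz symbols of the known quantization of symplectic maps
\cite{Ze,Ch,Io}. The new statement is the second line, which occurs on
every $X$ of dimension at least four.

The lower bound in that line is a converse to Egorov's theorem. It
holds for every diffeomorphism and requires only three smooth symbols
(Theorem \ref{t2.1}). It also has a form in which no map is given in
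advance: unitary operators which preserve the class of Toeplitz
operators with Lipschitz symbol up to $o(p^{-1/3})$ converge, along a
subsequence, to a bi-Lipschitz symplectic homeomorphism (Corollary
\ref{c2.3}).

The upper bound (Theorem \ref{t5.1}) is the harder half. It shows that
at precision $O(p^{-1/3})$ the quantization cannot distinguish two
isotopic symplectic forms with the same volume form. This has no
classical counterpart. By the Eliashberg--Gromov theorem \cite{MS}, a
non-symplectic diffeomorphism is not a uniform limit of symplectic ones,
so the unitary operators cannot be obtained by quantizing symplectic
approximations of $\varphi$.

The closest earlier results known to us lie at the two ends of this
scale. For a fixed symplectic form on the sphere or the two-torus,
Ioos--Kazhdan--Polterovich \cite{IKP} proved that quantizations of the
same minimal dimension are unitarily equivalent up to $O(p^{-1})$. At
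the other end, the uniqueness theorems for almost multiplicative maps of
Gong--Lin \cite{GL} and Lin \cite{Lin} derive unitary equivalence up to
$o(1)$ from traces and $K$-theory, without a rate. A transition between
rigidity and flexibility at the quantum length was found by
Charles--Polterovich \cite{CP2} for a different quantity, the energy
needed to displace a state. To our knowledge neither bound in the second
line of \eqref{0.4} was known.

The lower bound comes from the functional $\Tr A_1[A_2,A_3]$, which
Hastings--Loring \cite{HL} related to the index of almost commuting
matrices. Its variation is given by the Chern--Simons transgression
formula and is essentially cubic. The exponent $1/3$ thus arises much as
it does in Onsager's conjecture \cite{CET}.

For the upper bound we express $P_p$, by polynomial extrapolation in
$p$, in terms of about $(p/q)^{n-1}$ copies of Bergman projections of a
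lower level $q$. Each copy has rank about $q^n$, and is carried from one
symplectic form to the other in about $q^{1/2}$ steps of length
$q^{-1/2}$. All steps are performed simultaneously, on separate copies.
The number of states needed is therefore
\begin{equation}\label{0.5}
(p/q)^{n-1}\cdot q^{n}\cdot q^{1/2}.
\end{equation}
This is at most $p^n$ exactly when $q^{-1/2}\geqslant p^{-1/3}$. The
device of replacing a homotopy by a direct sum is borrowed from the
classification theory of $C^*$-algebras \cite{Da}. The bookkeeping of
scales is in the spirit of quantitative $K$-theory \cite{OY}, and the
last step is a quantitative form of cancellation in the stable range
\cite{Ri}. No result from these theories is needed in the proofs.

Section \ref{s1} collects the analytic estimates, and Section \ref{s2}
proves the lower bound. In Section \ref{s3} we introduce an equivalence
relation for projections which keeps track of scales. In Section
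\ref{s4} we show that the $n$-th finite differences of the Bergman
projections are carried by points. Section \ref{s5} proves the upper
bound, and Section \ref{s6} derives \eqref{0.4} and its consequences.

\section{Toeplitz operators with Lipschitz symbol}\label{s1}

Throughout the paper $X$ is a compact connected manifold of dimension
$2n$. Distances, balls, volumes and Lipschitz constants refer to a fixed
auxiliary Riemannian metric. Symbols are real-valued. The letters $c,C$
denote positive constants independent of $p$, which may change from line
to line. All tensor powers are assumed to be large enough.

\subsection{Spectral gap and Bergman kernel}\label{s1.1}

We shall vary the symplectic form together with the other choices, so we
give a name to the whole collection.

\begin{definition}\label{d1.1}
A \emph{quantization datum} $\cD$ on $X$ consists of a Riemannian metric
$g^{TX}$, a Hermitian bundle $E\neq0$ with Hermitian connection, and a
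Hermitian line bundle $L$ with Hermitian connection $\nabla^L$, such
that $\om=\frac{\imat}{2\pi}(\nabla^L)^2$ is symplectic. Two data are
\emph{isotopic} if they are the ends of a smooth family
$(\cD_t)_{t\in[0,1]}$, whose bundles are defined on $X\times[0,1]$.
\end{definition}

The polar decomposition of $\om$ with respect to $g^{TX}$ gives an
almost complex structure compatible with both. Put
$\bE=\Lambda^\bullet(T^{*(0,1)}X)\otimes E$. Let $D_p$ be the spin$^c$
Dirac operator on $L^2(X,L^p\otimes\bE)$, defined by the Clifford action
$\mathbf c$ and the Clifford connection $\nabla$, see
\cite[\S1.3]{MM07}. It is self-adjoint on the Sobolev space $H^1$. We
write $\mH_p=\Ker D_p$, denote by $P_p$ the orthogonal projection on
$\mH_p$, and view $T_{f,p}=P_pfP_p$ as an operator on $\mH_p$. The
normalized trace on $\mH_p$ is $\tr=\Tr/\dim\mH_p$. For a datum $\cD_t$
we write $\om_t$, $D_{t,p}$, $\mH_{t,p}$, $P_{t,p}$ and $T^t_{f,p}$.

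The following results are known.

\begin{theorem}\label{t1.2}
Let $\cD$ be a quantization datum.
\begin{itemize}
\item[(a)] For $v\in H^1$ we have
$\norm{D_pv}\geqslant c\sqrt p\,\norm{(1-P_p)v}$. For $v\in\mH_p$ we
have $\norm{\nabla v}\leqslant C\sqrt p\,\norm v$.
\item[(b)] Uniformly on $X$, with $dv_X$ the volume form of $g^{TX}$,
\[
\Tr P_p(x,x)\,dv_X=\big(\rank(E)\,p^n+O(p^{n-1})\big)\,\om^n/n!\,.
\]
\item[(c)] The relation \eqref{0.2} holds for smooth symbols, with the
Poisson bracket of $(X,2\pi\om)$.
\item[(d)] The relations \eqref{0.1} hold for continuous symbols.
\end{itemize}
The constants in {\rm(a)} and {\rm(b)} are uniform when $\cD$ varies in
a compact smooth family.
\end{theorem}

Part (a) consists of the spectral gap of \cite{MM02} and of a direct
consequence of the Lichnerowicz formula $D_p^2=\nabla^*\nabla+O(p)$, on
which that gap is based. Part (b), with its uniformity, is the leading
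term of the expansion of \cite{DLM}. Part (c) is
\cite[Theorem 1.1]{MM08}, and part (d) is proved in \cite{BMMP}.

\subsection{Commutators and deformations}\label{s1.2}

We record two standard consequences of the spectral gap. Estimates of
the first kind appear in \cite{BMMP,CP1}.

\begin{lemma}\label{l1.3}
Let $F=\bigoplus_jL^{a_j}$ with all $a_j\geqslant a$, and let
$P=\bigoplus_jP_{a_j}$. For every Lipschitz section $u$ of $\End(F)$,
\begin{equation}\label{1.1}
\norm{[P,u]}\leqslant Ca^{-1/2}\norm{\nabla u}_\infty\,.
\end{equation}
For Lipschitz functions $f,g$, with $\norm{\cdot}_{HS}$ the
Hilbert--Schmidt norm,
\begin{gather}
\norm{(1-P_p)fP_p}_{HS}^2\leqslant Cp^{n-1}\int_X|df|^2,\label{1.2}\\
\norm{[T_{f,p},T_{g,p}]}\leqslant Cp^{-1}\Lip(f)\Lip(g).\label{1.3}
\end{gather}
\end{lemma}

\begin{proof}
Let $D=\bigoplus_jD_{a_j}$. Then $[D,u]=\mathbf c(\nabla u)$, so for
$v\in\Ker D$ the gap gives
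\[
\norm{(1-P)uv}\leqslant Ca^{-1/2}\norm{\mathbf c(\nabla u)v}.
\]
Applied to $u$ and $u^*$, this proves \eqref{1.1}. For $F=L^p$ and
$u=f$, we square, sum over an orthonormal basis of $\mH_p$, and use
Theorem \ref{t1.2}(b). This gives \eqref{1.2}. Finally \eqref{1.3}
follows from \eqref{1.1} and
$T_{fg,p}-T_{f,p}T_{g,p}=P_pf(1-P_p)gP_p$.
\end{proof}

Let $(\cD_t)$ be a smooth family. We identify the Hermitian bundles
$L_t$ and $\bE_t$ with $L_0$ and $\bE_0$ by parallel transport in $t$.
After multiplying by the square root of the ratio of the Riemannian
volume forms, all $P_{t,p}$ act on the same Hilbert space. These
identifications commute with multiplication by functions.

\begin{lemma}\label{l1.4}
We have $\norm{P_{t,p}-P_{s,p}}\leqslant C\sqrt p\,|t-s|$. If
$\nabla^L_t$ does not depend on $t$, then
$\norm{P_{t,p}-P_{s,p}}\leqslant C|t-s|$. In particular
$\dim\mH_{t,p}$ does not depend on $t$.
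\end{lemma}

\begin{proof}
For $v\in\mH_{s,p}$ we have
\[
\norm{D_{t,p}v}=\norm{(D_{t,p}-D_{s,p})v}
\leqslant C|t-s|\big(\norm{\nabla v}+\norm v\big)
+Cp\,\norm{\nabla^L_t-\nabla^L_s}_\infty\norm v\,.
\]
Theorem \ref{t1.2}(a) turns this into the asserted bounds for
$(1-P_{t,p})P_{s,p}$. The same holds with $s$ and $t$ exchanged.
\end{proof}

\section{Stability of the Poisson bracket under perturbations}\label{s2}

For a quantization datum and Lipschitz functions $f_1,f_2,f_3$, set
\[
I(f_1,f_2,f_3)=\fint_Xf_1\{f_2,f_3\}\,\om^n.
\]
For an operator $A$ on $\mH_p$ let $\norm A_3=(\tr|A|^3)^{1/3}$. Note
that $\norm A_3\leqslant\norm A$.

\begin{theorem}\label{t2.1}
Let $\cD_0,\cD_1$ be quantization data, not necessarily isotopic, and
let $U_p:\mH_{0,p}\to\mH_{1,p}$ be unitary operators defined for
infinitely many $p$. For $j=1,2,3$ let $f_{j,p}$ and $g_{j,p}$ be
functions with bounded Lipschitz constants which converge uniformly to
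$f_j$ and $g_j$. Put
\[
\var_p=\max_j\,\norm{U_pT^0_{f_{j,p},p}U_p^*-T^1_{g_{j,p},p}}_3\,.
\]
Then
\begin{equation}\label{2.1}
\big|I_0(f_1,f_2,f_3)-I_1(g_1,g_2,g_3)\big|
\leqslant\liminf_{p\to\infty}\,p\,\var_p^3\,.
\end{equation}
\end{theorem}

The proof uses the trilinear form $\tau(A_1,A_2,A_3)=\tr A_1[A_2,A_3]$.
It is alternating, by the cyclicity of the trace.

\begin{lemma}\label{l2.2}
For $f_{j,p}$ as in Theorem \ref{t2.1},
\[
p\,\tau(T_{f_{1,p},p},T_{f_{2,p},p},T_{f_{3,p},p})\longrightarrow
\imat\,I(f_1,f_2,f_3).
\]
\end{lemma}

\begin{proof}
For fixed smooth symbols this follows from \eqref{0.1} and \eqref{0.2}.
By \eqref{1.3},
\[
|p\,\tau(T_{h_1,p},T_{h_2,p},T_{h_3,p})|
\leqslant C\norm{h_1}_\infty\Lip(h_2)\Lip(h_3).
\]
Since $\tau$ is alternating, the sup norm can be placed on any of the
three symbols. We may thus replace $f_{j,p}$ by $f_j$, one symbol at a
time, with error $o(1)$. Next we approximate $f_j$ by smooth functions,
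uniformly and in $H^1$, with bounded Lipschitz constants. The left-hand
side changes by an arbitrarily small amount, uniformly in $p$, and so
does $I(f_1,f_2,f_3)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2.1}]
Put $A_j=U_pT^0_{f_{j,p},p}U_p^*$, $B_j=T^1_{g_{j,p},p}$ and
$G_j=B_j-A_j$. In the expansion of
$\tau(A_1+G_1,A_2+G_2,A_3+G_3)$ let $S_k$ be the sum of the terms with
$k$ entries $G_j$. Summing over cyclic permutations of the indices, we
find
\[
\sum_{\rm cyc}\tr G_1[A_2,A_3]=S_1,\qquad
\sum_{\rm cyc}\tr G_1[B_2,B_3]=S_1+2S_2+3S_3\,.
\]
Since $\tau(B)-\tau(A)=S_1+S_2+S_3$, we obtain the transgression formula
\begin{equation}\label{2.2}
\tau(B)-\tau(A)=\frac12\sum_{\rm cyc}\tr G_1\big([A_2,A_3]+[B_2,B_3]\big)
-\frac12\tr G_1[G_2,G_3].
\end{equation}
By \eqref{1.3} and H\"older's inequality for Schatten norms,
\[
p\,|\tau(B)-\tau(A)|\leqslant C\var_p+p\,\var_p^3\,.
\]
We may assume that the lower limit in \eqref{2.1} is finite. Then
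$\var_p\to0$ along a subsequence which realizes it, and Lemma \ref{l2.2}
gives \eqref{2.1}.
\end{proof}

\begin{corollary}\label{c2.3}
Let $U_p$ be unitary operators on $\mH_p$. Assume that for every smooth
$f$ there are functions $g_p,g'_p$, with bounded sup norms and Lipschitz
constants, such that
\begin{equation}\label{2.3}
\norm{U_pT_{f,p}U_p^*-T_{g_p,p}}+\norm{U_p^*T_{f,p}U_p-T_{g'_p,p}}
=o(p^{-1/3}).
\end{equation}
Then there is a bi-Lipschitz homeomorphism $\varphi$ of $X$, with
$\varphi^*\om=\om$ almost everywhere, such that along a subsequence
$\norm{U_pT_{f,p}U_p^*-T_{f\circ\varphi,p}}\to0$ for all continuous $f$.
\end{corollary}

\begin{proof}
Choose a countable set of smooth functions which is dense in
$\cC^0(X,\R)$. By the Arzel\`a--Ascoli theorem and a diagonal argument,
there is a subsequence along which
\[
U_pT_{f,p}U_p^*-T_{\Phi f,p}\to0,\qquad U_p^*T_{f,p}U_p-T_{\Psi f,p}\to0
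\]
for every $f$ in this set and some continuous functions $\Phi f,\Psi f$.
By Theorem \ref{t1.2}(d), $\Phi$ and $\Psi$ extend to mutually inverse
isometric algebra automorphisms of $\cC^0(X,\R)$ which preserve the mean
value, and the two limits hold for all continuous $f$. Hence
$\Phi f=f\circ\varphi$ for a homeomorphism $\varphi$ which preserves the
Liouville measure.

For smooth $f$, every uniform limit point of $(g_p)$ along the
subsequence equals $f\circ\varphi$, by \eqref{0.1}. So
$g_p\to f\circ\varphi$ uniformly, and $f\circ\varphi$ is Lipschitz. The
same applies to $\varphi^{-1}$. Thus $\varphi$ is bi-Lipschitz. For
smooth $f_1,f_2,f_3$, Theorem \ref{t2.1} now gives
\[
\fint_X(f_1\circ\varphi)\{f_2\circ\varphi,f_3\circ\varphi\}\,\om^n
=\fint_Xf_1\{f_2,f_3\}\,\om^n
=\fint_X(f_1\circ\varphi)\,(\{f_2,f_3\}\circ\varphi)\,\om^n .
\]
The functions $f_1\circ\varphi$ are dense in $\cC^0(X,\R)$, so
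$\{f_2\circ\varphi,f_3\circ\varphi\}=\{f_2,f_3\}\circ\varphi$ almost
everywhere. Letting $f_2,f_3$ run through the coordinates of an
embedding of $X$, we see that $d\varphi$ is symplectic almost
everywhere.
\end{proof}

\section{Equivalence of projections at a given scale}\label{s3}

A \emph{module} is a Hilbert space with a projection-valued Borel
measure on $X$, so that bounded Borel functions act on it. The space
$L^2(X,L^p\otimes\bE)$ is a module. A \emph{configuration} is a finite
family $A$ of points of $X$, repetitions being allowed. It defines the
module $\ell^2(A)$, and we also write $A$ for the identity operator of
this module.

For a bounded operator $V$ between modules, put
\[
\ell(V)=\sup_{\Lip(f)\leqslant1}\norm{Vf-fV}.
\]
This seminorm measures how far $V$ moves supports. It satisfies
\[
\ell(V^*)=\ell(V),\quad
\ell(VW)\leqslant\ell(V)\norm W+\norm V\ell(W),\quad
\ell\Big(\bigoplus_iV_i\Big)=\max_i\ell(V_i).
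\]
Taking $f=\min(d(\cdot,S),d(S,S'))$, we also get, for Borel sets $S,S'$
at positive distance,
\begin{equation}\label{3.1}
\norm{1_{S'}V1_S}\leqslant\ell(V)/d(S,S').
\end{equation}

\begin{definition}\label{d3.1}
Let $P,P'$ be orthogonal projections of finite rank on two modules. We
write $P\sim_rP'$ if there is a partial isometry $V$ with $V^*V=P$,
$VV^*=P'$ and $\ell(V)\leqslant r$. We say that $P$ has \emph{density at
most $\rho$ at scale $r$} if $\Tr(1_BP)\leqslant\rho R^{2n}$ for every
closed ball $B$ of radius $R\geqslant r$.
\end{definition}

If $P\sim_rP'\sim_{r'}P''$, then $P\sim_{r+r'}P''$. If $P_i\sim_rP'_i$
for all $i$, then $\bigoplus P_i\sim_r\bigoplus P'_i$, whatever the
number of summands. Densities add under direct sums. If $V$ realizes
$P\sim_rP'$, then $VfV^*-P'fP'=P'(Vf-fV)V^*$, hence
\begin{equation}\label{3.2}
\norm{V(PfP)V^*-P'fP'}\leqslant r\Lip(f).
\end{equation}
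By \eqref{1.1} and Theorem \ref{t1.2}(b), the Bergman projection $P_a$
satisfies $\ell(P_a)\leqslant Ca^{-1/2}$ and has density at most $Ca^n$
at every scale.

For $r>0$ fix a maximal $r$-separated set $\Gamma_r\subset X$, and
assign every point of $X$ to a nearest point of $\Gamma_r$, breaking
ties by a fixed order. We obtain a Borel partition of $X$ into
\emph{$r$-cells}. Each cell contains its center and lies in the ball of
radius $r$ around it. A ball of radius $R\geqslant r$ meets at most
$C(R/r)^{2n}$ cells. The cells can therefore be divided into $m_0$
classes, with $m_0$ independent of $r$, so that distinct cells of one
class are at distance at least $r$.

\begin{lemma}\label{l3.2}
{\rm(a)} Let $\chi_i$ be the indicator functions of finitely many Borel
sets at mutual distance at least $r$, and let $\chi=\sum\chi_i$. For
every operator $V$ on a module,
\[
\Big\|\chi V\chi-\sum_i\chi_iV\chi_i\Big\|\leqslant2\ell(V)/r.
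\]

{\rm(b)} Let $P$ be a projection, and let $W=WP$ satisfy
$\norm W\leqslant2$ and $W^*W\geqslant P/4$. Then the polar part $V$ of
$W$ satisfies $V^*V=P$, $\Ran V=\Ran W$, and
\[
\ell(V)\leqslant C\big(\ell(W)+\ell(P)\big),\qquad
\norm{V-W}\leqslant\norm{W^*W-P}.
\]
In particular, projections of finite rank with
$\norm{P-P'}\leqslant1/2$ satisfy $P\sim_rP'$ with
$r=C(\ell(P)+\ell(P'))$.

{\rm(c)} Let $Q$ be a projection of finite rank which commutes with the
indicator functions of a finite Borel partition $(S_i)$ into sets of
diameter at most $r$. Then $\ell(Q)\leqslant2r$, and $Q\sim_rA$ for a
configuration $A$. If $Q$ has density at most $\rho$ at scale $r$, then
$A$ has density at most $C\rho$ at scale $r$.
\end{lemma}

\begin{proof}
(a) For signs $s_i=\pm1$, the function $s=\sum s_i\chi_i$ is
$(2/r)$-Lipschitz on the union of the sets. Extend it to a
$(2/r)$-Lipschitz function $f$ on $X$. Then
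$\chi V\chi-sVs=s(fV-Vf)\chi$ has norm at most $2\ell(V)/r$. The average
of $sVs$ over all choices of signs is $\sum\chi_iV\chi_i$.

(b) We have $V=WM^{-1/2}$, where $M=W^*W+1-P$ has spectrum in $[1/4,4]$.
The Cauchy formula and the identity
$[(z-M)^{-1},f]=(z-M)^{-1}[M,f](z-M)^{-1}$ give
$\ell(M^{-1/2})\leqslant C\ell(M)$. Moreover
$\norm{V-W}=\norm{P-|W|}\leqslant\norm{P-W^*W}$. For the last assertion
take $W=P'P$.

(c) Choose $x_i\in S_i$, and let $A$ contain $x_i$ with multiplicity
$\rank(1_{S_i}Q)$. Let $V$ map each $\Ran(1_{S_i}Q)$ unitarily onto the
summand of $\ell^2(A)$ over $x_i$. Put $\bar f=\sum f(x_i)1_{S_i}$. Then
$[Q,f]=[Q,f-\bar f]$ and $Vf-fV=V(f-\bar f)$, and
$|f-\bar f|\leqslant r\Lip(f)$. The points of $A$ in a ball of radius
$R$ come from sets $S_i$ contained in the concentric ball of radius
$R+r$. This gives the bound on the density.
\end{proof}

The next lemma shows that every projection which is local at a given
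scale is a direct summand of a configuration of comparable density.

\begin{lemma}\label{l3.3}
For $\eta\in\,]0,1/2]$ there is $C_\eta>0$ with the following property.
Let $P$ be a projection of finite rank with $\ell(P)\leqslant r/C_\eta$
and density at most $\rho$ at scale $r$. Then there are projections
$\widetilde P\leqslant Q$ of finite rank such that $Q$ commutes with the
$r$-cells, $Q$ has density at most $C_\eta\rho$ at scale $r$, and
\begin{equation}\label{3.3}
\norm{P-\widetilde P}\leqslant\eta,\qquad
\ell(\widetilde P)\leqslant Cr,\qquad
P\oplus(Q-\widetilde P)\sim_{Cr}Q.
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi_i$ be the indicator functions of the $r$-cells, and put
$\theta=\eta^2/(2m_0)$. Let $Q_i$ be the spectral projection of
$\chi_iP\chi_i$ for $[\theta,1]$, and let $Q=\sum Q_i$. Since
$\rank Q_i\leqslant\theta^{-1}\Tr(\chi_iP)$, the density of $Q$ is as
stated.

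Let $v\in\Ker Q$, and write $v=v_1+\dots+v_{m_0}$ according to the
classes of cells. Each $v_k$ lies in $\Ker Q$. By Lemma \ref{l3.2}(a),
\[
\norm{Pv_k}^2\leqslant\big(\theta+2\ell(P)/r\big)\norm{v_k}^2
\leqslant2\theta\norm{v_k}^2,
\]
provided $C_\eta\geqslant2/\theta$. Hence
$\norm{Pv}\leqslant\eta\norm v$, that is, $\norm{(1-Q)P}\leqslant\eta$.

Let $\widetilde P$ be the projection on $Q(\Ran P)$. It has the same
rank as $P$, and $\norm{(1-\widetilde P)P}\leqslant\eta$. Therefore
$\norm{P-\widetilde P}\leqslant\eta$. Lemma \ref{l3.2}(b), applied to
$W=QP$, gives $P\sim_{Cr}\widetilde P$, and so
$\ell(\widetilde P)\leqslant Cr$. Finally the map $(v,v')\mapsto v+v'$
realizes $\widetilde P\oplus(Q-\widetilde P)\sim_{Cr}Q$.
\end{proof}

\section{Finite differences of Bergman projections}\label{s4}

In this section the datum is fixed. The dimension of $\mH_a$ is a
polynomial of degree $n$ in $a$, so its $n$-th finite difference is
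constant. We prove a local version of this fact at the level of
projections. For positive integers $a,b$ put
\[
P^+_{a,b}=\bigoplus_{j\text{ even}}P_{a+jb}^{\oplus\binom nj},\qquad
P^-_{a,b}=\bigoplus_{j\text{ odd}}P_{a+jb}^{\oplus\binom nj},
\qquad 0\leqslant j\leqslant n.
\]

\begin{proposition}\label{p4.1}
There are integers $K,b_0\geqslant1$ and a constant $C$ with the
following property. For $b\geqslant b_0$ and $a\geqslant Kb$ there are
configurations $A^+,A^-$, of density at most $Ca^n$ at scale $b^{-1/2}$,
such that
\begin{equation}\label{4.1}
P^+_{a,b}\oplus A^-\ \sim_{Cb^{-1/2}}\ P^-_{a,b}\oplus A^+.
\end{equation}
\end{proposition}

We shall use the Koszul complex of $n$ sections of $L^b$. Their common
zeros must be confined to small and well separated sets.

\begin{lemma}\label{l4.2}
There are $\kappa\in\,]0,1]$ and $C>0$ such that for all large $b$, with
$s=b^{-1/2}$, the following holds. There are a Lipschitz section
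$\sigma$ of $L^b\otimes\C^n$ and a Lipschitz function $w:X\to[0,1]$ with
\[
|\sigma|^2+w^2=1,\qquad|\nabla\sigma|+|dw|\leqslant C/s,
\]
such that $\{w\neq0\}$ is a finite union of Borel sets $S_i$ of diameter
at most $2s$ and at mutual distance at least $\kappa s$.
\end{lemma}

\begin{proof}
Write $\Gamma_s=\{x_1,x_2,\dots\}$. The open balls $B_i=B(x_i,s)$ cover
$X$. Let $e_i$ be a unit frame of $L^b$ on $B(x_i,3s)$ which is parallel
along the geodesics from $x_i$. The curvature of $L^b$ is $O(b)$, so
$|\nabla e_i|\leqslant Cbs=C/s$. Let $\psi_i:X\to[0,1]$ be equal to $1$
on $\overline B_i$ and vanish outside $B(x_i,2s)$, with
$\Lip(\psi_i)\leqslant C/s$. Put
\[
\zeta=\sum_i\psi_i\,e_i\otimes\xi_i\,,
\]
where the $\xi_i$ are independent and uniformly distributed in the unit
ball of $\C^n$. For every choice of the $\xi_i$ we have
$|\nabla\zeta|\leqslant C_1/s$, with a constant $C_1\geqslant1$.

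Let $\theta>0$ be small. For $x\in\partial B_i$, conditioning on the
$\xi_j$ with $j\neq i$ shows that $|\zeta(x)|\leqslant3\theta$ has
probability at most $(3\theta)^{2n}$. The sphere $\partial B_i$ has a
$(\theta s/C_1)$-net with at most $C\theta^{1-2n}$ points. So the event
that $|\zeta|\leqslant2\theta$ somewhere on $\partial B_i$ has
probability at most $C\theta$. This event depends only on the $\xi_j$
with $d(x_i,x_j)\leqslant3s$. It is thus independent of the family of
all the other events except a bounded number. By the Lov\'asz local
lemma \cite[Chapter 5]{AS}, for a fixed small $\theta$ independent of
$b$, we can choose the $\xi_i$ so that $|\zeta|>2\theta$ on all the
spheres $\partial B_i$.

The set $\{|\zeta|<\theta\}$ is then at distance at least $\kappa s$
from all the spheres, where $\kappa=\theta/C_1$. Let $S_i$ be its
intersection with $B_i\setminus\bigcup_{j<i}B_j$. For $i<j$, every path
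from $S_i$ to $S_j$ meets $\partial B_i$, so
$d(S_i,S_j)\geqslant\kappa s$. It remains to set
\[
\alpha=\frac\pi2\min\big(1,|\zeta|/\theta\big),\qquad
\sigma=\frac{\sin\alpha}{|\zeta|}\,\zeta,\qquad w=\cos\alpha.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{p4.1}]
Write $P^\pm=P^\pm_{a,b}$, $P=P^+\oplus P^-$ and $s=b^{-1/2}$. The
projection $P$ acts on the sections of $F\otimes\bE$, where
$F=\Lambda^\bullet(L^b\otimes\C^n)\otimes L^a$. Let $\pi^\pm$ be the
projections on the even and odd parts of $F$, so that $P^\pm=\pi^\pm P$.
With $\sigma,w$ from Lemma \ref{l4.2}, put
\[
u=\sigma\wedge{}+(\sigma\wedge)^*+w\,(\pi^+-\pi^-),\qquad
h=u\pi^+u-\pi^-.
\]
Then $u=u^*$ and $u^2=|\sigma|^2+w^2=1$. Where $w=0$, the map $u$ is
odd, so $h=0$. Thus $h$ vanishes outside $\bigcup S_i$.

Let $\eta>0$ be a small number, to be fixed below. In this proof
$O(\eta)$ denotes an operator of norm at most an absolute constant times
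$\eta$. Put $r=\kappa s/10$. By \eqref{1.1}, both $\norm{[P,u]}$ and
$\ell(P)/r$ are at most $C(b/a)^{1/2}$. We choose $K$ so large that for
$a\geqslant Kb$
\[
\norm{[P,u]}\leqslant\eta,\qquad
\ell(P)\leqslant r\min(\eta,1/C_\eta).
\]
Lemma \ref{l3.3} gives projections $\widetilde P^\pm\leqslant Q^\pm$ for
$P^\pm$. Put
\[
Q=Q^+\oplus Q^-,\qquad G=uP^+u,\qquad G'=Q^--\widetilde P^-.
\]
Both $G$ and $G'$ are projections. Since $u$ commutes with functions,
$G\sim_{Cs}P^+$. We have $[P,h]=O(\eta)$ and
\begin{equation}\label{4.2}
G-P^-=hP+O(\eta)=PhP+O(\eta).
\end{equation}
In particular $G=GP+O(\eta)$. As $PG'=P^-G'=O(\eta)$, it follows that
$GG'=O(\eta)$. Hence $Y=G+G'$ satisfies
\begin{equation}\label{4.3}
Y^2=Y+O(\eta),\qquad Y=Q^-+(G-P^-)+O(\eta).
\end{equation}

We show that $Y$ is almost block diagonal. Let $S'_i$ be the union of
the $r$-cells which meet $S_i$. These sets have diameter at most $3s$
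and mutual distance at least $r$. Let $\chi_i=1_{S'_i}$ and
$\chi=\sum\chi_i$. Since $h=\chi h=h\chi$ and $[P,h]=O(\eta)$, Lemma
\ref{l3.2}(a) gives
\[
hP=\chi hP\chi+O(\eta)=\sum_i\chi_ihP\chi_i+O(\eta).
\]
We also have $(1-Q)P=O(\eta)$. By \eqref{4.2} and \eqref{4.3}, the
self-adjoint operator
\[
Y'=Q^-+Q\Big(\sum_i\chi_i(G-P^-)\chi_i\Big)Q
\]
therefore equals $Y+O(\eta)$. It satisfies $Y'=QY'Q$, and it commutes
with the partition of $X$ formed by the $S'_i$ and the remaining
$r$-cells. Let $R$ be its spectral projection for $]1/2,\infty[$. Then
$R\leqslant Q$, the projection $R$ commutes with the same partition, and
$R=Y+O(\eta)$.

Consider the operator $W(v,v')=R(Gv+G'v')$. We have
\[
WW^*=R+O(\eta),\qquad W^*W=G\oplus G'+O(\eta),\qquad\ell(W)\leqslant Cs.
\]
We now fix $\eta$ small enough for Lemma \ref{l3.2}(b) to apply and for
$\Ran W=\Ran R$ to hold. Then $G\oplus G'\sim_{Cs}R$. With \eqref{3.3}
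this gives
\[
P^+\oplus Q^-\ \sim_{Cs}\ G\oplus G'\oplus P^-\ \sim_{Cs}\ R\oplus P^-.
\]
By Lemma \ref{l3.2}(c), $Q^-$ and $R$ are equivalent at scale $Cs$ to
configurations of density at most $Ca^n$ at scale $s$.
\end{proof}

\section{Quantizations with the same Liouville measure}\label{s5}

We can now prove the upper bound.

\begin{theorem}\label{t5.1}
Let $\cD_0,\cD_1$ be isotopic quantization data with $\om_0^n=\om_1^n$.
There is $C>0$ such that for all large $p$ there is a unitary operator
$U_p:\mH_{0,p}\to\mH_{1,p}$ with
\begin{equation}\label{5.1}
\norm{U_pT^0_{f,p}U_p^*-T^1_{f,p}}\leqslant Cp^{-1/3}\Lip(f)
\end{equation}
for every Lipschitz function $f$.
\end{theorem}

No assumption is made on the volume forms along the isotopy. The proof
has three steps. We first obtain an equivalence after adding a
configuration to each side. We then show that the two configurations can
be taken equal. Finally we cancel the common configuration. In this
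section $\var=p^{-1/3}$.

\begin{proposition}\label{p5.2}
Let $\cD_0,\cD_1$ be isotopic. There are configurations $A_0,A_1$, of
density at most $Cp^n$ at scale $C\var$, such that
$P_{0,p}\oplus A_0\sim_{C\var}P_{1,p}\oplus A_1$.
\end{proposition}

\begin{proof}
We compute in the free abelian group generated by symbols $[t,a]$, one
for each Bergman projection $P_{t,a}$ of the isotopy. A direct sum $Z$
of such projections has a class $[Z]$ in this group. Put
\[
\partial_b[t,a]=\sum_{j=0}^n(-1)^j\binom nj[t,a+jb].
\]
For $t=0,1$ this is the class $[P^+_{a,b}]-[P^-_{a,b}]$ for the datum
$\cD_t$. Let $K$ be an integer for which Proposition \ref{p4.1} holds
for both $\cD_0$ and $\cD_1$.

\emph{Extrapolation.}
Define $k_0$ by $2^{k_0}\leqslant p^{2/3}<2^{k_0+1}$, and let $k_1$ be
the largest integer with $(K+1)2^{k_1}\leqslant p$. For
$k_0\leqslant k\leqslant k_1$ let $a_k$ be the integer in
$[K2^k,(K+1)2^k[$ which is congruent to $p$ modulo $2^k$, and let
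$N_k=(p-a_k)/2^k$. Put
\[
\lambda_k(t)=\sum_{j=0}^{n-1}c_{k,j}\,[t,a_k+j2^k],\qquad
c_{k,j}=\prod_{\substack{0\leqslant i<n\\ i\neq j}}\frac{N_k-i}{j-i}\,,
\]
and $\lambda_{k_1+1}(t)=[t,p]$. Up to sign, $c_{k,j}$ is a product of
two binomial coefficients, so it is an integer, and
$|c_{k,j}|\leqslant C(p/2^k)^{n-1}$. By Lagrange's formula, if each
symbol $[t,a]$ is replaced by the value at $a$ of a polynomial of degree
less than $n$, then $\lambda_k(t)$ becomes its value at $p$.

For $k_0\leqslant k\leqslant k_1$ we can write
\[
\lambda_{k+1}(t)-\lambda_k(t)=\sum_{j=0}^{J}m_j\,[t,a_k+j2^k],
\qquad J=2(K+n),
\]
with integers $|m_j|\leqslant C(p/2^k)^{n-1}$. This combination
annihilates polynomials of degree less than $n$. So $\sum m_jz^j$ is
divisible by $(1-z)^n$ in $\Z[z]$. Since the degree is bounded, the
coefficients $m_{k,j}$ of the quotient also satisfy
$|m_{k,j}|\leqslant C(p/2^k)^{n-1}$. Summing over $k$, we obtain
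\begin{equation}\label{5.2}
[t,p]=\lambda_{k_0}(t)+\sum_{k=k_0}^{k_1}\sum_{j=0}^{J-n}
m_{k,j}\,\partial_{2^k}[t,a_k+j2^k].
\end{equation}
For $t=0,1$, Proposition \ref{p4.1} applies to each term of the double
sum, at a scale $C2^{-k/2}\leqslant C\var$. Counted with the
multiplicities $|m_{k,j}|$, the projections and configurations involved
have total density at most
\begin{equation}\label{5.3}
C\sum_{k\leqslant k_1}(p/2^k)^{n-1}\,2^{kn}\leqslant Cp^n
\end{equation}
at scale $C\var$.

\emph{Deformation at the lowest level.}
The levels $a$ which occur in $\lambda_{k_0}$ are comparable to
$p^{2/3}$. By Lemmas \ref{l1.4} and \ref{l3.2}(b), there is a
subdivision $0=t_0<\dots<t_M=1$ with $M\leqslant Cp^{1/3}$ such that
$P_{t_i,a}\sim_{C\var}P_{t_{i+1},a}$ for all these levels. We have
\begin{equation}\label{5.4}
\lambda_{k_0}(0)-\lambda_{k_0}(1)=\sum_{j=0}^{n-1}\sum_{i=0}^{M-1}
c_{k_0,j}\big([t_i,a_{k_0}+j2^{k_0}]-[t_{i+1},a_{k_0}+j2^{k_0}]\big).
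\end{equation}
Counted with the multiplicities $|c_{k_0,j}|$, the projections in
\eqref{5.4} have total density at most
\begin{equation}\label{5.5}
C\,(p^{1/3})^{n-1}\cdot(p^{2/3})^n\cdot p^{1/3}=Cp^n.
\end{equation}

\emph{Summation.}
By \eqref{5.2} and \eqref{5.4}, $[0,p]-[1,p]$ is a sum of differences
$[Y]-[Y']$, where $Y$ and $Y'$ are equivalent at scale $C\var$ after the
addition of configurations. A negative coefficient is absorbed by
exchanging $Y$ and $Y'$. Let $Z$ and $Z'$ be the direct sums of all the
$Y$ and of all the $Y'$, with their multiplicities. Then
\[
[0,p]-[1,p]=[Z]-[Z'],\qquad Z\oplus A\sim_{C\var}Z'\oplus A',
\]
with configurations $A,A'$. By \eqref{5.3} and \eqref{5.5}, $Z$, $A$ and
$A'$ have density at most $Cp^n$ at scale $C\var$. Moreover
$\ell(Z)\leqslant C\var$. The first identity says that
$P_{0,p}\oplus Z'$ and $P_{1,p}\oplus Z$ have the same summands. Hence
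\[
P_{0,p}\oplus Z\oplus A\ \sim_{C\var}\ P_{0,p}\oplus Z'\oplus A'
\ \sim_{C\var}\ P_{1,p}\oplus Z\oplus A'.
\]
By Lemmas \ref{l3.3} and \ref{l3.2}(c), there is a projection $Z^c$ with
$\ell(Z^c)\leqslant C\var$ such that $Z\oplus Z^c\sim_{C\var}A''$, for a
configuration $A''$ of density at most $Cp^n$ at scale $C\var$. We add
$Z^c$ to both sides, and take $A_0=A\oplus A''$ and $A_1=A'\oplus A''$.
\end{proof}

The equality of the volume forms is used only in the next lemma.

\begin{lemma}\label{l5.3}
Let $\cD_0,\cD_1$ be as in Theorem \ref{t5.1}. Assume that
$P_{0,p}\oplus A_0\sim_rP_{1,p}\oplus A_1$ for some configurations
$A_0,A_1$ and some $r\geqslant p^{-1/2}$. Then there is a configuration
$B$, of density at most $Cp^n$ at scale $r$, such that
$A_0\oplus B\sim_{Cr}A_1\oplus B$.
\end{lemma}

\begin{proof}
Move each point of $A_0$ and $A_1$ to the center of its $r$-cell. It
suffices to treat the new configurations, for which the assumed
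equivalence holds at scale $3r$. For $S\subset\Gamma_r$ let $A_i(S)$ be
the number of points of $A_i$ in $S$, and let $S^+$ be the set of
centers within distance $14r$ of $S$. We claim that
\begin{equation}\label{5.6}
A_0(S)\leqslant A_1(S^+)+Cp^nr^{2n}\,|S^+\setminus S|.
\end{equation}

Let $S\neq\emptyset$, let $\Omega$ be the union of the cells with center
in $S$, and put
\[
g=\max\big(0,\,1-d(\cdot,\Omega)/(12r)\big),\qquad v=\vol\{0<g<1\}.
\]
The set $\{0<g<1\}$ is covered by the cells with center in
$S^+\setminus S$, so $v\leqslant Cr^{2n}|S^+\setminus S|$. The
differential $dg$ vanishes almost everywhere outside this set.

Let $N_i(\theta)$ be the number of eigenvalues of $T^i_{g,p}$ greater
than $\theta$. By \eqref{3.2}, the compressions of $g$ to the ranges of
$P_{0,p}\oplus A_0$ and $P_{1,p}\oplus A_1$ are unitarily equivalent up
to an error of norm at most $1/4$. The min-max principle gives
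\begin{equation}\label{5.7}
N_0(3/4)+A_0(S)\leqslant N_1(1/2)+A_1(S^+).
\end{equation}
For $\lambda\in[0,1]$ and $\theta\in\{1/2,3/4\}$ we have
$|1_{\lambda>\theta}-\lambda|\leqslant4\lambda(1-\lambda)$. Hence, by
\eqref{1.2} and $r\geqslant p^{-1/2}$,
\begin{align*}
|N_i(\theta)-\Tr T^i_{g,p}|
&\leqslant4\Tr\big(T^i_{g,p}-(T^i_{g,p})^2\big)\\
&=4\Tr T^i_{g-g^2,p}+4\norm{(1-P_{i,p})gP_{i,p}}^2_{HS}
\leqslant Cp^nv.
\end{align*}
Since $\om_0^n=\om_1^n$, Theorem \ref{t1.2}(b) shows that
$\Tr T^1_{g,p}-\Tr T^0_{g,p}=\int_Xg\beta$, for a function $\beta$ with
$|\beta|\leqslant Cp^{n-1}$. We have $\int_X\beta=0$, because
$\dim\mH_{0,p}=\dim\mH_{1,p}$. By the $L^1$ Poincar\'e inequality on the
connected manifold $X$,
\[
|\Tr T^1_{g,p}-\Tr T^0_{g,p}|\leqslant Cp^{n-1}\int_X|dg|
\leqslant Cp^{n-1}v/r\leqslant Cp^nv.
\]
Thus $N_1(1/2)-N_0(3/4)\leqslant Cp^nv$, and \eqref{5.7} gives
\eqref{5.6}.

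Let $B$ consist of $\lceil Cp^nr^{2n}\rceil$ copies of $\Gamma_r$, with
the constant $C$ of \eqref{5.6}. Then
$(A_0\oplus B)(S)\leqslant(A_1\oplus B)(S^+)$ for every $S$. The two
configurations have the same cardinality. By Hall's marriage theorem
there is a bijection between them which moves each point by at most
$14r$. The corresponding unitary operator is the required equivalence.
\end{proof}

We turn to cancellation. The idea is that $\mH_p$ has room for another
copy of a sparse configuration, almost orthogonal to two given copies.

\begin{lemma}\label{l5.4}
For a given datum there are $c_1,C_1,r_0>0$ with the following property.
Let $p^{-1/2}\leqslant r\leqslant r_0$, let $A$ be a configuration of
density at most $c_1p^n$ at scale $r$, let $B$ be any configuration, and
let $Y$ be a projection of finite rank. If
$Y\oplus A\sim_rP_p\oplus B\oplus A$, then $Y\sim_{C_1r}P_p\oplus B$.
\end{lemma}

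\begin{proof}
Put $\Pi=P_p\oplus B\oplus A$, and let $V$ realize the equivalence. Let
$\iota_1$ be the restriction of $V$ to $\ell^2(A)$, and let $\iota_2$ be
the inclusion of $\ell^2(A)$ as the last summand of $\Ran\Pi$. These are
isometries into $\Ran\Pi$ with $\ell(\iota_m)\leqslant r$. We have
$Y\sim_r\Pi-\iota_1\iota_1^*$, while $\Pi-\iota_2\iota_2^*$ is
$P_p\oplus B$. It is therefore enough to prove
\begin{equation}\label{5.8}
\Pi-\iota_1\iota_1^*\sim_{Cr}\Pi-\iota_2\iota_2^*.
\end{equation}

Let $\eta>0$ be a small absolute constant, and let $R=Nr$, where $N$ is
a large constant depending on $\eta$. We choose $r_0$ so that $Nr_0$ is
small. Write $\Gamma_{4R}=\{x_i\}$. The balls $B_i=B(x_i,R)$ are at
mutual distance at least $2R$. Let $\chi_i=1_{B_i}$ and
$g_i=\max(0,1-\sqrt p\,d(\cdot,B_i))$. Both $g_i-\chi_i$ and $dg_i$ are
supported in a shell of volume at most $CR^{2n-1}p^{-1/2}$. By
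\eqref{1.2} and Theorem \ref{t1.2}(b),
\[
\Tr\big(T_{\chi_i,p}-T_{\chi_i,p}^2\big)
=\norm{(1-P_p)\chi_iP_p}_{HS}^2\leqslant Cp^{n-1/2}R^{2n-1},
\qquad\Tr T_{\chi_i,p}\geqslant2c_2\,p^nR^{2n},
\]
where $c_2>0$ depends only on the datum. The number of eigenvalues of
$T_{\chi_i,p}$ in $[1-\eta,1]$ is at least
$\Tr T_{\chi_i,p}-\eta^{-1}\Tr(T_{\chi_i,p}-T_{\chi_i,p}^2)$. As
$R\sqrt p\geqslant N$, it is at least $c_2p^nR^{2n}$ when $N$ is large.
The operator $\chi_iP_p\chi_i$ has the same nonzero eigenvalues. So
there is a space of sections supported in $B_i$, of dimension at least
$c_2p^nR^{2n}$, on which
\begin{equation}\label{5.9}
\norm{(1-P_p)v}^2\leqslant\eta\norm v^2.
\end{equation}

In this space we impose that $\iota_1^*v$ vanish at the points of $A$ in
$B(x_i,2R)$. By \eqref{3.1}, this implies
\begin{equation}\label{5.10}
\norm{\iota_1^*v}\leqslant\norm v/N.
\end{equation}
Take $c_1=4^{-2n}c_2/2$. The closed ball of radius $4R$ around $x_i$
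then contains at most $c_2p^nR^{2n}/2$ points of $A$. Hence the
dimension which remains is at least the cardinality of the part $A_i$ of
$A$ in the $4R$-cell of $x_i$. Choose an isometry from $\ell^2(A_i)$
into the remaining space, and let $k$ be the direct sum of these
isometries.

Then $k$ is an isometry defined on $\ell^2(A)$, with
$\ell(k)\leqslant5R$ and $\iota_2^*k=0$. We apply Lemma \ref{l3.2}(a) to
the operators $1-\Pi$ and $\iota_1\iota_1^*$, whose seminorms are at
most $Cr$. With \eqref{5.9} and \eqref{5.10} we obtain
\[
\norm{(1-\Pi)k}^2+\norm{\iota_1^*k}^2\leqslant\eta+N^{-2}+C/N
\leqslant2\eta
\]
for $N$ large. For $m=1,2$ let $k_m$ be the polar part of
$(\Pi-\iota_m\iota_m^*)k$. By Lemma \ref{l3.2}(b), $k_m$ is an isometry
into $\Ran\Pi$ whose range is orthogonal to that of $\iota_m$, and
$\ell(k_m)\leqslant CR$. Moreover $\norm{k_m-k}$ is at most an absolute
constant times $\sqrt\eta$.

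The operator $\Pi-(k_m-\iota_m)(k_m-\iota_m)^*$ is a reflection of
$\Ran\Pi$ which exchanges $k_m$ and $\iota_m$. Hence
$\Pi-\iota_m\iota_m^*\sim_{CR}\Pi-k_mk_m^*$. For small $\eta$ we have
$\norm{k_1k_1^*-k_2k_2^*}\leqslant1/2$, so
$\Pi-k_1k_1^*\sim_{CR}\Pi-k_2k_2^*$ by Lemma \ref{l3.2}(b). This proves
\eqref{5.8}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t5.1}]
Let $A_0,A_1$ be given by Proposition \ref{p5.2}, and $B$ by Lemma
\ref{l5.3}. Put $A=A_0\oplus B$. For a constant $M\geqslant1$ and
$r=M\var$, the configuration $A$ has density at most $Mp^n$ at scale
$r$, and
\[
P_{0,p}\oplus A\sim_rP_{1,p}\oplus A.
\]
Divide the points of $A$ in each $r$-cell as evenly as possible among
$m$ configurations $A^{(1)},\dots,A^{(m)}$. Each of them has density at
most $C(Mp^n/m+r^{-2n})$ at scale $r$. Since $r^{-2n}=o(p^n)$, this is
at most $c_1p^n$ for a fixed $m$ and all large $p$. The same bound then
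holds at all larger scales.

We apply Lemma \ref{l5.4} $m$ times to the datum $\cD_1$, removing one
$A^{(j)}$ each time. The scales which occur are $O(\var)$, so they are
less than $r_0$ for large $p$. We conclude that
$P_{0,p}\sim_{C\var}P_{1,p}$, and \eqref{3.2} gives \eqref{5.1}.
\end{proof}

\section{How accurately can a diffeomorphism be quantized}\label{s6}

For two isotopic data put
\[
\Delta_p(\cD_0,\cD_1)=\inf_U\ \sup_{\Lip(f)\leqslant1}
\norm{UT^0_{f,p}U^*-T^1_{f,p}},
\]
where $U$ runs over the unitary operators from $\mH_{0,p}$ to
$\mH_{1,p}$. Adding a constant to $f$ does not change the difference, so
$\Delta_p$ is bounded.

\begin{theorem}\label{t6.1}
Let $\cD_0,\cD_1$ be isotopic quantization data. As $p\to\infty$,
\begin{itemize}
\item[(a)] $\Delta_p(\cD_0,\cD_1)\asymp1$ if $\om_0^n\neq\om_1^n$;
\item[(b)] $\Delta_p(\cD_0,\cD_1)\asymp p^{-1/3}$ if $\om_0^n=\om_1^n$
and $\om_0\neq\om_1$;
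\item[(c)] $\Delta_p(\cD_0,\cD_1)=O(p^{-1/2})$ if $\om_0=\om_1$.
\end{itemize}
\end{theorem}

\begin{proof}
(a) The forms $\om_0^n$ and $\om_1^n$ define the same orientation and
have the same integral. So some smooth $f$ has different mean values for
them. The trace is invariant under unitary conjugation, and \eqref{0.1}
gives $\Delta_p\geqslant c$.

(b) The upper bound is Theorem \ref{t5.1}. The two Poisson brackets
differ and the two volume forms agree. Hence there are smooth functions
$f_1,f_2,f_3$, with Lipschitz constants at most $1$, for which
$I_0\neq I_1$. By Theorem \ref{t2.1},
\begin{equation}\label{6.1}
\liminf_{p\to\infty}p^{1/3}\Delta_p(\cD_0,\cD_1)\geqslant
\big|I_0(f_1,f_2,f_3)-I_1(f_1,f_2,f_3)\big|^{1/3}>0.
\end{equation}

(c) Use the isotopy to identify $L_1$ with $L_0$ and $E_1$ with $E_0$.
Then $\nabla^L_1-\nabla^L_0=\imat\,\alpha$ for a closed real form
$\alpha$. Closed forms with periods in $2\pi\Z$ are removed by gauge
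transformations. So the connection of $L_1^p$ is gauge equivalent to
that of $L_0^p$ plus $\imat\,\alpha_p$, where $\alpha_p$ lies in a fixed
compact set of harmonic forms.

We absorb $\imat\,\alpha_p$ in the connection of $E_1$. We then
interpolate linearly the Riemannian metrics and the connections on $E$,
keeping $\nabla^L_0$ fixed. All these paths of data lie in one compact
smooth family. By the second estimate of Lemma \ref{l1.4}, a bounded
number of applications of Lemma \ref{l3.2}(b) gives
$P_{0,p}\sim_{Cp^{-1/2}}P_{1,p}$. We conclude by \eqref{3.2}.
\end{proof}

We can now prove the result announced in the introduction.

\begin{theorem}\label{t6.2}
Let $\cD$ be a quantization datum on $X$, and let $\varphi$ be a
diffeomorphism of $X$ isotopic to the identity. Then the error
$\delta_p(\varphi)$ defined in \eqref{0.3} satisfies \eqref{0.4}.
\end{theorem}

\begin{proof}
The data $\cD_0=\varphi^*\cD$ and $\cD_1=\cD$ are isotopic. Pull-back by
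$\varphi$ is a unitary operator from $\mH_p$ to $\mH_{0,p}$, and it
conjugates $T_{f,p}$ to $T^0_{f\circ\varphi,p}$. The constants $\Lip(f)$
and $\Lip(f\circ\varphi)$ are comparable. Hence
$\delta_p(\varphi)\asymp\Delta_p(\varphi^*\cD,\cD)$, and Theorem
\ref{t6.1} applies.
\end{proof}

The same unitary operators serve for all continuous observables.

\begin{corollary}\label{c6.3}
Let $\varphi$ be a volume-preserving diffeomorphism isotopic to the
identity. There are $C>0$ and, for large $p$, unitary operators $U_p$ on
$\mH_p$ such that
\[
\norm{U_pT_{f,p}U_p^*-T_{f\circ\varphi,p}}
\leqslant C\sup\big\{|f(x)-f(y)|:d(x,y)\leqslant p^{-1/3}\big\}
\]
for every continuous function $f$.
\end{corollary}

\begin{proof}
Let $\var=p^{-1/3}$, and let $\mu$ be the supremum on the right. Since
$X$ is a geodesic space, $|f(x)-f(y)|\leqslant\mu(1+d(x,y)/\var)$. The
function $f_\var(x)=\inf_y\big(f(y)+\mu\,d(x,y)/\var\big)$ therefore
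satisfies $|f-f_\var|\leqslant\mu$ and $\Lip(f_\var)\leqslant\mu/\var$.
Apply Theorem \ref{t6.2} to $f_\var$.
\end{proof}

\begin{remark}\label{r6.4}
For $n\geqslant2$, every Darboux ball supports volume-preserving
diffeomorphisms which are isotopic to the identity and not symplectic.
Thus Corollary \ref{c2.3} fails on every such $X$ if $o(p^{-1/3})$ is
replaced by $O(p^{-1/3})$ in \eqref{2.3}. The lower bound \eqref{6.1}
uses only the norm $\norm\cdot_3$. So the exponent $1/3$ is the same for
all normalized Schatten norms of order between $3$ and $\infty$.
\end{remark}

\begin{remark}\label{r6.5}
Let $B\subset X$ be a symplectic ball and $\Omega\subset X$ an open set
in which $B$ cannot be embedded symplectically, for instance by Gromov's
non-squeezing theorem \cite{Gr}. By Corollary \ref{c2.3}, no
diffeomorphism which maps $B$ into $\Omega$ can be quantized with error
$o(p^{-1/3})$. By Theorem \ref{t6.2}, each such diffeomorphism which
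preserves the volume and is isotopic to the identity can be quantized
with error $O(p^{-1/3})$.
\end{remark}

\begin{remark}\label{r6.6}
Assume that $(X,\om,g^{TX})$ is K\"ahler with $g^{TX}$ associated to
$\om$, and that $L$, $E$ are holomorphic and carry their Chern
connections. Then $\mH_p=H^0(X,L^p\otimes E)$ for large $p$, see
\cite{MM07}. Theorem \ref{t6.2} therefore applies to the usual Toeplitz
operators on holomorphic sections, for example on the homogeneous
polynomials of degree $p$ for $X=\C\mathbb P^n$. The isotopy assumption
in Theorems \ref{t5.1} and \ref{t6.2} provides the deformation
\eqref{5.4}. We do not determine here which other mapping classes can be
quantized.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AS} N. Alon and J. H. Spencer, \emph{The probabilistic method},
4th ed., Wiley, 2016.

\bibitem{BMMP} T. Barron, X. Ma, G. Marinescu and M. Pinsonnault,
\emph{Semi-classical properties of Berezin--Toeplitz operators with
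$\cC^k$-symbol}, J. Math. Phys. \textbf{55} (2014), 042108.

\bibitem{Be} F. A. Berezin, \emph{Quantization}, Izv. Akad. Nauk SSSR
Ser. Mat. \textbf{38} (1974), 1116--1175.

\bibitem{BMS} M. Bordemann, E. Meinrenken and M. Schlichenmaier,
\emph{Toeplitz quantization of K\"ahler manifolds and $gl(N)$,
$N\to\infty$ limits}, Comm. Math. Phys. \textbf{165} (1994), 281--296.

\bibitem{BG} L. Boutet de Monvel and V. Guillemin, \emph{The spectral
theory of Toeplitz operators}, Ann. of Math. Studies 99, Princeton Univ.
Press, 1981.

\bibitem{Ch} L. Charles, \emph{Semi-classical properties of geometric
quantization with metaplectic correction}, Comm. Math. Phys.
\textbf{270} (2007), 445--480.

\bibitem{CP1} L. Charles and L. Polterovich, \emph{Sharp correspondence
principle and quantum measurements}, Algebra i Analiz \textbf{29}
(2017); arXiv:1510.02450.

\bibitem{CP2} L. Charles and L. Polterovich, \emph{Quantum speed limit
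versus classical displacement energy}, Ann. Henri Poincar\'e \textbf{19}
(2018), 1215--1257.

\bibitem{CET} P. Constantin, W. E and E. S. Titi, \emph{Onsager's
conjecture on the energy conservation for solutions of Euler's
equation}, Comm. Math. Phys. \textbf{165} (1994), 207--209.

\bibitem{Da} M. Dadarlat, \emph{Reduction to dimension three of local
spectra of real rank zero $C^*$-algebras}, J. Reine Angew. Math.
\textbf{460} (1995), 189--212.

\bibitem{DLM} X. Dai, K. Liu and X. Ma, \emph{On the asymptotic
expansion of Bergman kernel}, J. Differential Geom. \textbf{72} (2006),
1--41.

\bibitem{GL} G. Gong and H. Lin, \emph{Almost multiplicative morphisms
and $K$-theory}, Internat. J. Math. \textbf{11} (2000), 983--1000.

\bibitem{Gr} M. Gromov, \emph{Pseudo holomorphic curves in symplectic
manifolds}, Invent. Math. \textbf{82} (1985), 307--347.

\bibitem{HL} M. B. Hastings and T. A. Loring, \emph{Almost commuting
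matrices, localized Wannier functions, and the quantum Hall effect},
J. Math. Phys. \textbf{51} (2010), 015214.

\bibitem{Io} L. Ioos, \emph{Geometric quantization of symplectic maps
and Witten's asymptotic conjecture}, Adv. Math. \textbf{387} (2021),
107840.

\bibitem{IKP} L. Ioos, D. Kazhdan and L. Polterovich, \emph{Almost
representations of algebras and quantization}, Amer. J. Math.
\textbf{145} (2023); arXiv:2005.11693.

\bibitem{KS} I. Kachkovskiy and Y. Safarov, \emph{Distance to normal
elements in $C^*$-algebras of real rank zero}, J. Amer. Math. Soc.
\textbf{29} (2016), 61--80.

\bibitem{Lin} H. Lin, \emph{Homomorphisms from AH-algebras}, J. Topol.
Anal. \textbf{9} (2017), 67--125.

\bibitem{MM02} X. Ma and G. Marinescu, \emph{The spin$^c$ Dirac operator
on high tensor powers of a line bundle}, Math. Z. \textbf{240} (2002),
651--664.

\bibitem{MM07} X. Ma and G. Marinescu, \emph{Holomorphic Morse
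inequalities and Bergman kernels}, Progress in Math. 254, Birkh\"auser,
2007.

\bibitem{MM08} X. Ma and G. Marinescu, \emph{Toeplitz operators on
symplectic manifolds}, J. Geom. Anal. \textbf{18} (2008), 565--611.

\bibitem{MS} D. McDuff and D. Salamon, \emph{Introduction to symplectic
topology}, 3rd ed., Oxford Univ. Press, 2017.

\bibitem{OY} H. Oyono-Oyono and G. Yu, \emph{On quantitative operator
$K$-theory}, Ann. Inst. Fourier \textbf{65} (2015), 605--674.

\bibitem{Po12} L. Polterovich, \emph{Quantum unsharpness and symplectic
rigidity}, Lett. Math. Phys. \textbf{102} (2012), 245--264.

\bibitem{Po16} L. Polterovich, \emph{Quantum footprints of symplectic
rigidity}, Eur. Math. Soc. Newsl. \textbf{102} (2016), 16--21.

\bibitem{Ri} M. A. Rieffel, \emph{The cancellation theorem for
projective modules over irrational rotation $C^*$-algebras}, Proc.
London Math. Soc. \textbf{47} (1983), 285--302.

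\bibitem{Ze} S. Zelditch, \emph{Index and dynamics of quantized contact
transformations}, Ann. Inst. Fourier \textbf{47} (1997), 305--363.

\end{thebibliography}

\end{document}
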